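\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dome}{Dome}

\title{Sharp bi-Lipschitz extension of quasiconformal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 30C62; Secondary 30C65, 30F40, 30F60}
\keywords{Quasiconformal map, bi-Lipschitz extension, hyperbolic metric, visual extension}

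\begin{document}

\begin{abstract}
A $K$-quasiconformal self-map of the disk is shown to have the same boundary values as a $K$-bi-Lipschitz diffeomorphism of the hyperbolic plane. Likewise, a $K$-quasiconformal map of the sphere extends to a volume-preserving $K$-bi-Lipschitz diffeomorphism of hyperbolic $3$-space. Both constructions are conformally natural. The constant $K$ is optimal, and it replaces the bound $K^{3/2}$ that comes from the work of Ahlfors, Thurston, Reimann and McMullen. In contrast, we prove that for every $K>1$ some $K$-quasiconformal map of the sphere has no extension to the ball with linear dilatation at most $K$.
\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism $F$ between hyperbolic manifolds is $L$-bi-Lipschitz if
\begin{equation}\label{BLdef}
L^{-1}d(x,y)\le d(F(x),F(y))\le L\,d(x,y)
\end{equation}
for all $x$ and $y$, where $d$ is the hyperbolic distance. A $K$-quasiconformal self-map $f$ of the unit disk $\DD$ need not satisfy~\eqref{BLdef} for any $L$. However, Epstein, Marden and Markovic~\cite{EMM} proved that it satisfies~\eqref{BLdef} with $L=K$ up to an additive error $a(K)$, and that the multiplicative constant $K$ cannot be improved.

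Can the additive error be removed by replacing $f$ with another homeomorphism that has the same boundary values? To the best of our knowledge, this question goes back to~\cite{EMM}. The extensions of Beurling--Ahlfors~\cite{BA} and Douady--Earle~\cite{DE} give some constant $L=L(K)$. The best explicit bound that we know of is $L=K^{3/2}$, which follows from the three-dimensional result recalled below. Our first theorem gives an affirmative answer.

An assignment $f\mapsto F$ is called \textit{conformally natural} if it sends $g_1\circ f\circ g_2$ to $g_1\circ F\circ g_2$ whenever $g_1,g_2$ are hyperbolic isometries that both preserve or both reverse orientation.

\begin{theorem}\label{thmdisk}
To every $K$-quasiconformal homeomorphism $f\colon\DD\to\DD$ one can assign, in a conformally natural way, a $K$-bi-Lipschitz diffeomorphism $F\colon\DD\to\DD$ with the same boundary values as $f$.
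\end{theorem}

By naturality, a $K$-quasiconformal map between arbitrary hyperbolic surfaces is homotopic to a $K$-bi-Lipschitz diffeomorphism. This strengthens Wolpert's inequality~\cite{Wo}, according to which the lengths of closed geodesics change by a factor of at most $K$. For surfaces of finite area, that inequality and Thurston's theory of stretch maps~\cite{Th2} yield a $K$-Lipschitz homeomorphism, but give no control of its inverse.

We deduce Theorem~\ref{thmdisk} from a result about the sphere $\Sph$ that bounds the ball model $\B$ of hyperbolic $3$-space. Ahlfors~\cite{Ah64} proved that quasiconformal maps of $\Sph$ extend to $\B$. An equivariant extension was developed in the work of Ahlfors~\cite{Ah75}, Thurston~\cite[Chapter 11]{Th}, Reimann~\cite{Re} and McMullen~\cite{Mc}. In the form that is standard in the theory of Kleinian groups~\cite[Theorem 2.5 and Corollary B.23]{Mc}, it turns a $K$-quasiconformal conjugacy into a $K^{3/2}$-bi-Lipschitz one. We obtain the sharp constant.

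\begin{theorem}\label{thmball}
Every $K$-quasiconformal homeomorphism $f\colon\Sph\to\Sph$ extends continuously, in a conformally natural way, to a volume-preserving $K$-bi-Lipschitz diffeomorphism $F\colon\B\to\B$.
\end{theorem}

In particular, $K$-quasiconformally conjugate Kleinian groups have $K$-bi-Lipschitz equivalent quotients. The constant in both theorems is optimal for every $K$, even if one gives up naturality, smoothness and preservation of volume (Example~\ref{radial}).

The distortion of an extension can also be measured by its \textit{linear dilatation} $H(F)$, the essential supremum of the ratio of the largest and the smallest singular values of $DF$. For planar maps this is the usual maximal dilatation, so one might expect that $H(F)\le K$ can be arranged as well. This turns out to be false.

\begin{theorem}\label{thmdil}
For every $K>1$ there is a $K$-quasiconformal homeomorphism $f\colon\Sph\to\Sph$ such that $H(F)>K$ for every quasiconformal homeomorphism $F\colon\B\to\B$ with boundary values $f$.
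\end{theorem}

Other bi-Lipschitz extensions in the hyperbolic metric are surveyed by Matsuzaki~\cite{Ma}. Bishop~\cite{Bi} showed that the boundary values of a $K$-quasiconformal map of $\DD$ have an extension that is both $(K+\epsilon)$-quasiconformal and $C(K,\epsilon)$-bi-Lipschitz. The extension in Theorem~\ref{thmball} is the one of~\cite{Ah75,Th,Re,Mc}: the map $f$ is joined to the identity by a flow, and the velocity field of the flow is extended to $\B$ by visual averaging. This construction and the identity in Lemma~\ref{identity} are due to those authors. We include proofs because the result depends on the exact constants. The new step is Proposition~\ref{strain}, where the strain of the extended field is estimated one direction at a time, with no loss.

The visual extension is introduced in Section~\ref{visualsec}, and its strain is estimated in \S\ref{strainsec}. Integrating the estimate along a flow, we obtain Theorem~\ref{thmball} in \S\ref{ballsec}. Theorem~\ref{thmdisk} is derived in \S\ref{surfacesec}, along with its consequences for the Teichm\"uller metric and for Sullivan's convex hull theorem. Section~\ref{dilsec}, which is independent of the preceding ones, gives a lower bound for linear dilatation. In \S\ref{concludesec} we use it to prove Theorem~\ref{thmdil}, and we state two questions.

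Quasiconformal maps are sense-preserving, while M\"obius transformations may reverse orientation. The ball $\B\subset\R^3$ carries the metric $2\abs{dx}/(1-\abs{x}^2)$, with inner product $\langle\cdot,\cdot\rangle$. The Euclidean inner product and norm are written $x\cdot y$ and $\abs{x}$. We identify $\Sph$ with $\C\cup\{\infty\}$ by stereographic projection, and let $\sigma$ be the area measure on $\Sph$ normalized by $\sigma(\Sph)=1$.

\section{Visual extension of a vector field}\label{visualsec}

A vector field on $\Sph$ is regarded as a map $v\colon\Sph\to\R^3$ with $v(\xi)\cdot\xi=0$. If $g$ is a M\"obius transformation of $\overline{\B}$, the pullback of a vector field on $\Sph$ or on $\B$ is $g^*v=(Dg)^{-1}(v\circ g)$.

\begin{definition}
The \textit{visual extension} of a continuous vector field $v$ on $\Sph$ is
\begin{equation}\label{Edef}
Ev(x)=\frac34\,Dg(0)\int_{\Sph}g^*v\,d\sigma,\qquad x\in\B,
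\end{equation}
where $g$ is any M\"obius transformation of $\overline\B$ with $g(0)=x$.
\end{definition}

Two choices of $g$ differ by an orthogonal map, which does not affect~\eqref{Edef}.

The Killing fields of $\B$ are spanned by the infinitesimal rotations about $0$ and by the fields
\[
Z_e(x)=\tfrac12(1+\abs{x}^2)e-(e\cdot x)x,\qquad e\in\R^3.
\]
The restriction of $Z_e$ to the sphere is the tangential part of $e$, which we denote by
\[
X_e(\xi)=e-(e\cdot\xi)\xi .
\]

\begin{lemma}\label{basic}
Let $v$ be a continuous vector field on $\Sph$.

(a) $E(g^*v)=g^*(Ev)$ for every M\"obius transformation $g$ of $\overline\B$.

(b) If $v$ is the restriction of a Killing field $Z$, then $Ev=Z$.

(c) $Ev$ is smooth in $\B$. On each compact subset of $\B$, each of its derivatives is bounded by a constant times $\max\abs{v}$.

(d) $\abs{Ev}\le3\max\abs{v}$ in $\B$, and $Ev(x)\to v(\xi)$ as $x\to\xi\in\Sph$.
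\end{lemma}

\begin{proof}
If $g_0(0)=x$, then~\eqref{Edef}, applied with $g_0$ and with $g\circ g_0$, gives
\[
E(g^*v)(x)=\frac34\,Dg_0(0)\int_\Sph(g\circ g_0)^*v\,d\sigma=Dg(x)^{-1}Ev(g(x)).
\]
This is (a). Because of (a), it suffices to check (b) at the origin. An infinitesimal rotation vanishes at $0$ and has mean zero on $\Sph$. Also, $\int X_e\,d\sigma=2e/3$, so $EX_e(0)=e/2=Z_e(0)$.

For the remaining parts we use the transformation
\[
g_x(y)=\frac{(1-\abs{x}^2)y+(1+2x\cdot y+\abs{y}^2)x}{1+2x\cdot y+\abs{x}^2\abs{y}^2}
\]
in~\eqref{Edef}. The substitution $\xi=g_x(\eta)$ writes $Ev(x)$ as the integral of $v(\xi)$ against a kernel that is smooth on $\B\times\Sph$, which proves (c).

The conformal factor of $g_x$ is $1-\abs{x}^2$ at the origin and $(1-\abs{x}^2)/\abs{x+\eta}^2$ at $\eta\in\Sph$. Therefore
\begin{equation}\label{Ebound}
\abs{Ev(x)}\le\frac34\int_\Sph\abs{x+\eta}^2\,\abs{v(g_x(\eta))}\,d\sigma(\eta)
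\le3\int_\Sph\abs{v\circ g_x}\,d\sigma .
\end{equation}
As $x\to\xi\in\Sph$, we have
\[
g_x(\eta)=x+(1-\abs{x}^2)\frac{x+\eta}{\abs{x+\eta}^2}\to\xi,\qquad\eta\in\Sph\setminus\{-\xi\}.
\]
If $v(\xi)=0$, then $Ev(x)\to0$ by~\eqref{Ebound} and dominated convergence. In general, apply this to $v-X_e$ with $e=v(\xi)$ and use (b).
\end{proof}

\section{Strain estimates}\label{strainsec}

The symbols $\nabla$ and $\dv$ refer to the hyperbolic metric for fields on $\B$, and to the round metric for fields on $\Sph$. The \textit{strain} of a smooth vector field $V$ on $\B$ is the quadratic form
\[
Q_V(u)=\langle\nabla_uV,u\rangle .
\]
Its trace is $\dv V$. For a vector field $v$ of class $W^{1,2}$ on $\Sph$ we use the trace-free symmetric form
\[
Sv(X,Y)=\tfrac12\left(\nabla_Xv\cdot Y+\nabla_Yv\cdot X\right)-\tfrac12(\dv v)\,X\cdot Y .
\]
This is the trace-free part of half the Lie derivative of the metric. Hence its pointwise operator norm $\abs{Sv}$ is unaffected by a conformal change of the metric. In particular,
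\begin{equation}\label{Sinv}
\abs{S(g^*v)}=\abs{Sv}\circ g
\end{equation}
for M\"obius $g$. If $v$ is written as a complex function in a holomorphic coordinate, then $\abs{Sv}=\abs{\bar\partial v}$.

The next identity is a form of the relation between $S$ and visual averages found in~\cite{Ah75,Th,Re}; see also~\cite[Appendix B]{Mc}.

\begin{lemma}\label{identity}
Let $v$ be a continuous vector field of class $W^{1,2}$ on $\Sph$, and let $\abs{e}=1$. For the hyperbolic unit vector $u=e/2$ at the origin,
\begin{equation}\label{mainid}
Q_{Ev}(u)=3\int_\Sph Sv(X_e,X_e)\,d\sigma .
\end{equation}
\end{lemma}

\begin{proof}
By approximation and Lemma~\ref{basic}(c), we may assume that $v$ is smooth. Write $X=X_e$. Differentiating Lemma~\ref{basic}(a) along the flow of $Z_e$ gives $[Z_e,Ev]=E[X,v]$. At the origin we have $Z_e=u$ and $\nabla Z_e=0$, since $DZ_e$ and the Christoffel symbols vanish there. Thus $\nabla_uEv=E[X,v](0)$. The hyperbolic inner product at $0$ is four times the Euclidean one, and $[X,v]$ is tangent to $\Sph$, so
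\begin{equation}\label{id1}
Q_{Ev}(u)=4\cdot\frac34\int_\Sph[X,v]\cdot\frac e2\,d\sigma=\frac32\int_\Sph[X,v]\cdot X\,d\sigma .
\end{equation}

Let $h(\xi)=e\cdot\xi$. Then $X$ is the gradient of $h$, $\abs{X}^2=1-h^2$, and $\nabla_YX=-hY$ for every tangent vector $Y$. It follows that
\begin{align*}
[X,v]&=\nabla_Xv+hv,\\
\dv\big((v\cdot X)X\big)&=\nabla_Xv\cdot X-3h\,v\cdot X,\\
\dv\big(\abs{X}^2v\big)&=\abs{X}^2\dv v-2h\,v\cdot X .
\end{align*}
Set $I=\int h\,v\cdot X\,d\sigma$. Integrating the last two formulas, we find
\[
\int_\Sph\nabla_Xv\cdot X\,d\sigma=3I,\qquad\int_\Sph\abs{X}^2\dv v\,d\sigma=2I .
\]
The left side of~\eqref{mainid} equals $\frac32(3I+I)=6I$ by~\eqref{id1}. The right side equals $3(3I-I)=6I$.
\end{proof}

\begin{proposition}\label{strain}
Let $v$ be a continuous vector field of class $W^{1,2}$ on $\Sph$ with $\abs{Sv}\le m$ almost everywhere, and let $V=Ev$. Then $\dv V=0$. For any hyperbolic unit vectors $u,u'$ at the same point of $\B$,
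\begin{equation}\label{strain1}
\abs{Q_V(u)}\le2m
\end{equation}
and
\begin{equation}\label{strain2}
Q_V(u)-Q_V(u')\le6\sqrt{2/5}\;m .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{basic}(a) and~\eqref{Sinv}, it is enough to work at the origin. When $e$ runs through an orthonormal basis of $\R^3$, the numbers $Sv(X_e,X_e)$ add up to the trace of $Sv$, which is zero. So~\eqref{mainid} gives $\dv V=0$.

\textit{Proof of~\eqref{strain1}.} For $u=e/2$, the identity~\eqref{mainid} yields
\[
\abs{Q_V(u)}\le3m\int_\Sph\abs{X_e}^2\,d\sigma=3m\int_\Sph\big(1-(e\cdot\xi)^2\big)\,d\sigma=2m .
\]

\textit{Proof of~\eqref{strain2}.} The left side is maximized by a pair of orthogonal eigenvectors $u=e/2$, $u'=e'/2$. The vectors $a=(e+e')/\sqrt2$ and $b=(e-e')/\sqrt2$ are then orthonormal, and
\[
Sv(X_e,X_e)-Sv(X_{e'},X_{e'})=2Sv(X_a,X_b)\le2m\abs{X_a}\abs{X_b}.
\]
Since
\[
\int_\Sph\abs{X_a}^2\abs{X_b}^2\,d\sigma=\int_\Sph(1-\xi_1^2)(1-\xi_2^2)\,d\sigma=1-\frac23+\frac1{15}=\frac25,
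\]
the claim follows from~\eqref{mainid} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{remark}
Bounding the integrand of~\eqref{mainid} by $m$ would give $3m$ in~\eqref{strain1}, which corresponds to the constant $K^{3/2}$. Equality holds in~\eqref{strain1} when $X_e$ is an eigenvector of $Sv$ with eigenvalue $m$ almost everywhere. This is the case when $v(z)=2mz\log\abs{z}$ and $e$ points to $\infty$.
\end{remark}

\section{Bi-Lipschitz extension in the unit ball}\label{ballsec}

Let $\mu$ be a Beltrami coefficient on $\C$ with $\norm{\mu}_\infty\le k<1$. Denote by $f_t$ the quasiconformal map with coefficient $t\mu$ that fixes $0$, $1$ and $\infty$. We use the following classical facts about this family.

\begin{proposition}\label{ABprop}
For $0\le t\le1$ we have $\partial_tf_t=v_t\circ f_t$, where the vector fields $v_t$ on $\Sph$ have these properties.

(a) $v_t(\xi)$ is continuous on $[0,1]\times\Sph$.

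(b) $v_t\in W^{1,2}$ and $\abs{Sv_t}\le m(t):=k/(1-t^2k^2)$ almost everywhere.

(c) The modulus of continuity of $v_t$ is $O(\delta\log(1/\delta))$, uniformly in $t$.
\end{proposition}

\begin{proof}
By the Ahlfors--Bers theorem (\cite{AB}, \cite[Chapter V]{Ahb}), the function $f_t(z)$ is jointly continuous for $\abs{t}<1/k$ and $z\in\C$, and it is holomorphic in $t$. Moreover, $\partial_tf_t=v_t\circ f_t$ with
\[
v_t(\zeta)=-\frac1\pi\iint_\C\nu_t(z)\frac{\zeta(\zeta-1)}{z(z-1)(z-\zeta)}\,dx\,dy,\qquad
\nu_t\circ f_t=\frac{\mu}{1-\abs{t\mu}^2}\,\frac{\partial f_t}{\overline{\partial f_t}} .
\]
Cauchy's formula in $t$ shows that $\partial_tf_t(z)$ is jointly continuous. So is $f_t^{-1}(\zeta)$, and (a) follows on $\C$.

For $0\le t\le1$ we have $\abs{\nu_t}\le m(t)$. On the disk $\abs{\zeta}<3$, the function $v_t$ differs from the Cauchy transform of $\nu_t\chi_{\{\abs{z}<4\}}$ by a uniformly bounded holomorphic function. The Cauchy transform of a bounded compactly supported function $\nu$ is locally in $W^{1,2}$, has $\bar\partial$-derivative $\nu$, and has modulus of continuity $O(\norm{\nu}_\infty\delta\log(1/\delta))$. This proves (b) and (c) for $\abs{\zeta}\le2$. To cover the rest of the sphere, apply the same reasoning to the family $1/f_t(1/z)$.
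\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmball}]
Let $\mu$ be the Beltrami coefficient of $f$, and let $k=(K-1)/(K+1)$. In the notation of Proposition~\ref{ABprop}, $f_0$ is the identity and $f=g\circ f_1$ for a M\"obius transformation $g$. Note that
\begin{equation}\label{logK}
\int_0^12m(t)\,dt=\log\frac{1+k}{1-k}=\log K .
\end{equation}
Put $V_t=Ev_t$ in $\B$ and $V_t=v_t$ on $\Sph$. By Lemma~\ref{basic} and Proposition~\ref{ABprop}(a), this field is continuous on $[0,1]\times\overline\B$, and all its spatial derivatives are continuous on $[0,1]\times\B$. Proposition~\ref{strain} gives
\begin{equation}\label{Vt}
\dv V_t=0,\qquad\abs{Q_{V_t}(u)}\le2m(t)\quad\text{for unit vectors }u .
\end{equation}

\textit{Existence of the flow.} Let $x(t)$ be a trajectory of $V_t$ in $\B$, and let $r(t)=d(0,x(t))$. If $r(t)>0$ and $\gamma$ is the unit speed geodesic from $0$ to $x(t)$, then
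\[
r'(t)=\langle V_t(x(t)),\gamma'(r(t))\rangle=\langle V_t(0),\gamma'(0)\rangle+\int_0^{r(t)}Q_{V_t}(\gamma'(s))\,ds .
\]
Hence $\abs{r'}\le C(1+r)$, and no trajectory escapes from $\B$ in either direction of time. The flow of $V_t$ therefore consists of smooth diffeomorphisms $F_t\colon\B\to\B$, $0\le t\le1$, with $F_0$ the identity. We define $F=g\circ F_1$.

\textit{Distortion.} The first part of~\eqref{Vt} says that $F$ preserves volume. Let $u$ be a unit vector at $x\in\B$, and let $J=DF_t(x)u$. The covariant derivative of $J$ along the trajectory of $x$ is $\nabla_JV_t$, so
\begin{equation}\label{variation}
\frac{d}{dt}\log\langle J,J\rangle^{1/2}=\frac{Q_{V_t}(J)}{\langle J,J\rangle}.
\end{equation}
By~\eqref{logK} and~\eqref{Vt}, the length of $DF_1(x)u$ lies between $1/K$ and $K$. Thus $F$ is $K$-bi-Lipschitz.

\textit{Boundary values.} Suppose $x_n\in\B$ and $x_n\to\xi\in\Sph$. Since $\abs{V_t}$ is bounded, the curves $t\mapsto F_t(x_n)$ are equicontinuous in the Euclidean metric. Any subsequential limit $y(t)$ solves $y'=V_t(y)$ with $y(0)=\xi$. This limit lies in $\Sph$, because each $F_t$ is a homeomorphism of $\B$. By Proposition~\ref{ABprop}(c) and Osgood's uniqueness theorem, $y(t)=f_t(\xi)$. Consequently $F(x_n)\to f(\xi)$.

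\textit{Naturality.} Let $\tilde f=g_1\circ f\circ g_2$, and mark the objects associated with $\tilde f$ by a tilde. The coefficient $\tilde\mu$ is the pullback of $\mu$ under $g_2$, and pullback commutes with multiplication by real $t$. Hence $\tilde f_t=M_t\circ f_t\circ g_2$ for M\"obius transformations $M_t$, with $M_0=g_2^{-1}$. These depend smoothly on $t$, being determined by three smoothly moving points.

Let $Y_t=(\partial_tM_t)\circ M_t^{-1}$, which is a Killing field. Then $\tilde v_t=Y_t+(M_t^{-1})^*v_t$ on $\Sph$. Parts (a) and (b) of Lemma~\ref{basic} give $\tilde V_t=Y_t+(M_t^{-1})^*V_t$ in $\B$. This is the velocity field of the family $M_t\circ F_t\circ g_2$, which starts at the identity and therefore equals $\tilde F_t$. It follows that $\tilde F$ and $g_1\circ F\circ g_2$ differ by post-composition with a M\"obius transformation. Having the same boundary values, they coincide.
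\end{proof}

\begin{remark}\label{dilremark}
Subtracting the formulas~\eqref{variation} for two unit vectors at $x$ and using~\eqref{strain2}, we obtain $H(F)\le K^{3\sqrt{2/5}}\le K^{1.9}$.
\end{remark}

\section{Bi-Lipschitz maps between hyperbolic surfaces}\label{surfacesec}

\begin{proof}[Proof of Theorem~\ref{thmdisk}]
Let $\tau$ be the reflection of $\overline\B$ in the equatorial plane. It acts on $\Sph$ by $z\mapsto1/\bar z$. Its fixed set in $\B$ is the totally geodesic disk $P=\DD\times\{0\}$, which we identify isometrically with $\DD$.

Extend $f$ by reflection to a $K$-quasiconformal map $\hat f\colon\Sph\to\Sph$ that commutes with $\tau$. Let $\hat F$ be the extension of $\hat f$ given by Theorem~\ref{thmball}. By naturality $\hat F$ commutes with $\tau$, so $\hat F(P)=P$. The restriction $F$ of $\hat F$ to $P$ is a $K$-bi-Lipschitz diffeomorphism with the same boundary values as $f$.

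An isometry $g$ of $\DD$ is the restriction of a M\"obius transformation of $\Sph$ that commutes with $\tau$. The extension of this transformation to $\B$ acts on $P$ as $g$, since an isometry is determined by its boundary values. Thus the assignment $f\mapsto F$ inherits conformal naturality.
\end{proof}

\begin{example}\label{radial}
The map $f(z)=z\abs{z}^{K-1}$ is $K$-quasiconformal on the sphere and on the upper halfplane. Let $F$ be an $L$-bi-Lipschitz self-map of the upper halfspace, or of the upper halfplane, with the same boundary values.

The geodesics with endpoints $\{0,\infty\}$ and $\{-r,r\}$ meet orthogonally at the point $p(r)$ at height $r$ above $0$. By the stability of quasigeodesics, $F(p(r))$ is within a bounded distance of the geodesics with endpoints $\{0,\infty\}$ and $\{-r^K,r^K\}$. It is therefore within a bounded distance of $p(r^K)$. Comparing the images of $p(1)$ and $p(r)$, we get $K\log r\le L\log r+C$ for all $r>1$. Hence $L\ge K$, so Theorems~\ref{thmdisk} and~\ref{thmball} are sharp.
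\end{example}

For marked hyperbolic surfaces $X$ and $Y$, let $d_T(X,Y)=\inf\frac12\log K$ be the Teichm\"uller distance and let $d_{bL}(X,Y)=\inf\log L$. The infima are taken over the $K$-quasiconformal and the $L$-bi-Lipschitz maps that respect the markings. Up to normalization, $d_{bL}$ is the bi-Lipschitz metric studied in~\cite{LP}.

\begin{corollary}\label{surfcor}
A $K$-quasiconformal homeomorphism between complete hyperbolic surfaces, of finite or infinite type, is homotopic to a $K$-bi-Lipschitz diffeomorphism relative to the ideal boundary. Consequently,
\begin{equation}\label{metrics}
d_T\le d_{bL}\le2d_T .
\end{equation}
The factor $2$ is optimal for closed surfaces of each genus $g\ge2$.
\end{corollary}

\begin{proof}
Lift the homeomorphism to a map $f\colon\DD\to\DD$ and apply Theorem~\ref{thmdisk}. If $f\circ\gamma=\gamma'\circ f$ for deck transformations $\gamma,\gamma'$, then $F\circ\gamma=\gamma'\circ F$ by naturality. So $F$ descends to the surfaces, as does the geodesic homotopy from $f$ to $F$. This proves the first statement and the upper bound in~\eqref{metrics}. The lower bound holds because a sense-preserving $L$-bi-Lipschitz map is $L^2$-quasiconformal.

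For optimality, let $X$ have a simple closed geodesic of length $\ell$. Its standard collar has modulus $M$, where $M\ell\to\pi$ as $\ell\to0$. Stretching the collar to modulus $KM$ produces a $K$-quasiconformal map from $X$ onto a surface $Y$. The corresponding geodesic of $Y$ has length at most $\pi/(KM)$. Every homotopic $L$-bi-Lipschitz map therefore has $L\ge KM\ell/\pi$, and this lower bound tends to $K$.
\end{proof}

For a simply connected hyperbolic domain $\Omega\subset\Sph$, let $\Dome(\Omega)$ be the boundary in $\B$ of the convex hull of $\Sph\setminus\Omega$. With its intrinsic metric, the dome is isometric to $\DD$. Sullivan's convex hull theorem, with the constant of Bridgeman, Canary and Yarmola~\cite{BCY}, provides a $7.1695$-quasiconformal map $\phi\colon\Omega\to\Dome(\Omega)$. This map extends to the identity on $\partial\Omega$ and commutes with the conformal automorphisms of $\Sph$ that preserve $\Omega$.

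\begin{corollary}
There is a $7.1695$-bi-Lipschitz map from $\Omega$, with its Poincar\'e metric, onto $\Dome(\Omega)$ that has the same two properties.
\end{corollary}

\begin{proof}
Identify both surfaces with $\DD$ and apply Theorem~\ref{thmdisk} to $\phi$. The resulting map $F$ is equivariant by naturality. The maps $F$ and $\phi$ are quasi-isometries of $\DD$ with the same boundary values, so they are a bounded distance apart in the dome, and hence in $\B$. Thus they have the same limits at $\partial\Omega$.
\end{proof}

\section{A lower bound for the dilatation of an extension}\label{dilsec}

The map of Example~\ref{radial} has the extension $x\mapsto x\abs{x}^{K-1}$, which has linear dilatation $K$ and is conformal on each hemisphere $\abs{x}=r$. We show that an extension with almost the same dilatation and the same rate of growth must be almost conformal on these hemispheres, with a \emph{linear} error bound. This conflicts with a perturbation of the boundary map that changes its dilatation only to second order.

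A real $2\times2$ matrix $B$ acts on $\C$ by $w\mapsto B^+w+B^-\bar w$. The coefficients $B^\pm$ depend linearly on $B$, and
\begin{equation}\label{Bpm}
\norm{B}=\abs{B^+}+\abs{B^-},\qquad\det B=\abs{B^+}^2-\abs{B^-}^2 .
\end{equation}
For a real $3\times3$ matrix $A$, we write $A^-$ for the coefficient $B^-$ of its lower right $2\times2$ block $B$. Note that $\abs{A^-}\le\norm{A}$.

\begin{lemma}\label{matrix}
Suppose $\det A>0$ and the singular values $\lambda_1\ge\lambda_2\ge\lambda_3$ of $A$ satisfy $\lambda_1\le H\lambda_3$. Then
\begin{equation}\label{matrix1}
\abs{A^-}\le6\,(\det A-3A_{11}+2H).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta=\det A-3A_{11}+2H$ and $s=\lambda_1/H$, so that $s\le\lambda_3\le\lambda_2$. Since $\det A\ge Hs^2\lambda_2$ and $s^3-3s+2=(s-1)^2(s+2)$, we have
\begin{equation}\label{deficit}
\Delta\ge Hs^2(\lambda_2-s)+H(s-1)^2(s+2)+3(\lambda_1-A_{11}).
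\end{equation}
All three terms on the right are nonnegative.

\textit{Case 1.} $s<1/2$. Then $\abs{A^-}\le\lambda_1\le H/2\le\Delta$, by the middle term of~\eqref{deficit}.

\textit{Case 2.} $s\ge1/2$. Take a singular value decomposition $A=\sum\lambda_jp_jq_j^T$. The matrix $U=\sum p_jq_j^T$ belongs to $SO(3)$, and
\begin{equation}\label{decomp}
A=sU+(\lambda_1-s)p_1q_1^T+N,\qquad\norm{N}=\lambda_2-s .
\end{equation}
The lower right block of $U$ has norm $1$ and determinant $U_{11}$. By~\eqref{Bpm},
\[
\abs{U^-}=\tfrac12(1-U_{11}).
\]
Let $\alpha$ and $\beta$ be the first coordinates of $p_1$ and $q_1$. The lower right block of $p_1q_1^T$ has determinant $0$ and norm $\sqrt{(1-\alpha^2)(1-\beta^2)}\le1-\alpha\beta$. Hence
\[
\abs{(p_1q_1^T)^-}\le\tfrac12(1-\alpha\beta).
\]
Comparing the upper left entries in~\eqref{decomp} gives
\[
s(1-U_{11})+(\lambda_1-s)(1-\alpha\beta)=\lambda_1-A_{11}+N_{11}.
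\]
Altogether,
\[
\abs{A^-}\le\tfrac12(\lambda_1-A_{11}+N_{11})+\norm{N}\le\tfrac12(\lambda_1-A_{11})+\tfrac32(\lambda_2-s).
\]
Since $Hs^2\ge1/4$, the right side is at most $6\Delta$ by~\eqref{deficit}.
\end{proof}

We use the coordinates $z=e^{t+i\theta}$ on $\C\setminus\{0\}$. For $\kappa\ge1$ and $0<\epsilon\le1/10$, let
\begin{equation}\label{fdef}
f_{\kappa,\epsilon}(t,\theta)=\big(\kappa(t+2\epsilon\sin t\cos2\theta),\ \theta+\epsilon\cos t\sin2\theta\big).
\end{equation}
For $\kappa=1$ this differs from the identity by a periodic map with Lipschitz constant at most $5\epsilon\le1/2$. Therefore $f_{\kappa,\epsilon}$ is a sense-preserving bi-Lipschitz diffeomorphism of the cylinder. It defines a quasiconformal map of the sphere that fixes $0$ and $\infty$.

\begin{proposition}\label{lowerdil}
Every quasiconformal homeomorphism $F\colon\B\to\B$ with boundary values $f_{\kappa,\epsilon}$ satisfies
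\[
H(F)\ge\kappa+\frac{\epsilon}{48\pi}.
\]
\end{proposition}

\begin{proof}
Write $H=H(F)$. Linear dilatation is conformally invariant, so we may work in the upper halfspace. By reflection, $F$ extends to a quasiconformal map of $\R^3$ with $F(0)=0$. Such a map belongs to $W^{1,3}_{\mathrm{loc}}$, has positive Jacobian almost everywhere, and obeys the change of variables formula~\cite{Va}. It is also quasisymmetric~\cite[Chapter 11]{He}, so $\abs{F(x)}/\abs{F(y)}$ is uniformly bounded for $\abs{x}=\abs{y}>0$.

Put $t=\log\abs{x}$, and let $w\in\DD$ be the stereographic coordinate of $x/\abs{x}$ on the upper hemisphere. This identifies the halfspace conformally with $\R\times\DD$, equipped with the metric
\[
dt^2+\rho(w)^2\abs{dw}^2,\qquad\rho(w)=\frac{2}{1+\abs{w}^2}\ge1 .
\]
Write $F=(T,\Phi)$ in these coordinates. By~\eqref{fdef} and quasisymmetry, there is a constant $C$, depending on $F$, such that
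\begin{equation}\label{Tbound}
\abs{T(t,w)-\kappa t}\le C .
\end{equation}
Let $A$ be the matrix of $DF$ in the orthonormal frames given by the coordinate directions. Then
\[
A_{11}=\partial_tT,\qquad\abs{A^-}=\frac{\rho(\Phi)}{\rho(w)}\,\abs{\partial_{\bar w}\Phi}.
\]

Let $R$ be a positive multiple of $2\pi$, and let $W=(0,R)\times\DD$. The volume of $W$ is $2\pi R$. From~\eqref{Tbound} we get
\[
\int_W\det A\le2\pi(\kappa R+2C),\qquad\int_WA_{11}\ge2\pi(\kappa R-2C).
\]
Integrating~\eqref{matrix1} over $W$ therefore yields
\begin{equation}\label{upper}
\int_W\abs{A^-}\le24\pi(H-\kappa)R+96\pi C .
\end{equation}

To estimate this integral from below, note that for almost every $t$ the function $\Phi(t,\cdot)$ belongs to $W^{1,3}(\DD)$ and is continuous on $\overline\DD$. With $c=\epsilon\cos t$, Green's formula and~\eqref{fdef} give
\[
2\iint_\DD\partial_{\bar w}\Phi=\frac1i\int_{\partial\DD}\Phi\,dw=\int_0^{2\pi}e^{i(2\theta+c\sin2\theta)}\,d\theta ,
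\]
where $\iint$ refers to Euclidean area. The real part of the last integral is
\[
-\int_0^{2\pi}\sin2\theta\,\sin(c\sin2\theta)\,d\theta .
\]
Its absolute value is at least $\pi\abs{c}/2$, because $(\sin y)/y\ge1/2$ for $0<\abs{y}\le1$. Using $\rho\ge1$, we conclude that
\[
\iint_\DD\abs{A^-}\rho(w)^2\ge\iint_\DD\abs{\partial_{\bar w}\Phi}\ge\frac{\pi\epsilon}{4}\abs{\cos t}.
\]
The mean value of $\abs{\cos t}$ is $2/\pi$, so $\int_W\abs{A^-}\ge\epsilon R/2$. Compare this with~\eqref{upper} and let $R\to\infty$.
\end{proof}

\section{Conclusion}\label{concludesec}

\begin{proof}[Proof of Theorem~\ref{thmdil}]
Let $f=f_{\kappa,\epsilon}$ with $\kappa=K-\epsilon/200$, where $\epsilon$ is small enough that $\kappa>1$. Since $48\pi<200$, Proposition~\ref{lowerdil} shows that every quasiconformal extension of $f$ has $H(F)>K$.

It remains to check that $f$ is $K$-quasiconformal when $\epsilon$ is small. In the conformal coordinates $(t,\theta)$,
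\[
Df=\begin{pmatrix}\kappa a&4\kappa b\\ b&a\end{pmatrix},\qquad
a=1+2\epsilon\cos t\cos2\theta,\quad b=-\epsilon\sin t\sin2\theta .
\]
The pointwise dilatation $K_f\ge1$ thus satisfies
\[
K_f+\frac1{K_f}=\frac{(\kappa^2+1)a^2+(16\kappa^2+1)b^2}{\kappa(a^2-4b^2)}=\kappa+\frac1\kappa+O(\epsilon^2),
\]
with an implied constant that depends only on $K$. The right side equals
\[
K+\frac1K-\Big(1-\frac1{K^2}\Big)\frac{\epsilon}{200}+O(\epsilon^2),
\]
which is less than $K+1/K$ for small $\epsilon$. Hence $K_f\le K$ everywhere.
\end{proof}

Theorem~\ref{thmball} and Example~\ref{radial} determine the best bi-Lipschitz constant in the Ahlfors extension theorem. We have not determined the best linear dilatation. Theorem~\ref{thmdil} rules out the bound $K$, and Remark~\ref{dilremark} gives the bound $K^{1.9}$.

\begin{question}
Does every $K$-quasiconformal map of $\Sph$ have a quasiconformal extension to $\B$ with $H(F)\le CK$, where $C$ is an absolute constant?
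\end{question}

Quasiconformal maps of the $n$-sphere extend to the ball in all dimensions, by a theorem of Tukia and V\"ais\"al\"a~\cite{TV}. Our proof uses $n=2$ in an essential way in Proposition~\ref{ABprop}.

\begin{question}
For $n\ge3$, does every quasiconformal map of the $n$-sphere with linear dilatation $K$ extend to a $K$-bi-Lipschitz homeomorphism of hyperbolic $(n+1)$-space?
\end{question}

The argument of Example~\ref{radial} shows that no smaller constant is possible.

\begin{thebibliography}{99}

\bibitem{Ah64} L. V. Ahlfors, \emph{Extension of quasiconformal mappings from two to three dimensions}, Proc. Nat. Acad. Sci. U.S.A. \textbf{51} (1964), 768--771.

\bibitem{Ah75} L. V. Ahlfors, \emph{Invariant operators and integral representations in hyperbolic space}, Math. Scand. \textbf{36} (1975), 27--43.

\bibitem{Ahb} L. V. Ahlfors, \emph{Lectures on quasiconformal mappings}, 2nd ed., University Lecture Series, vol. 38, Amer. Math. Soc., Providence, RI, 2006.

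\bibitem{AB} L. V. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. (2) \textbf{72} (1960), 385--404.

\bibitem{BA} A. Beurling and L. V. Ahlfors, \emph{The boundary correspondence under quasiconformal mappings}, Acta Math. \textbf{96} (1956), 125--142.

\bibitem{Bi} C. J. Bishop, \emph{BiLipschitz approximations of quasiconformal maps}, Ann. Acad. Sci. Fenn. Math. \textbf{27} (2002), 97--108.

\bibitem{BCY} M. Bridgeman, R. Canary, and A. Yarmola, \emph{An improved bound for Sullivan's convex hull theorem}, Proc. Lond. Math. Soc. (3) \textbf{112} (2016), 146--168.

\bibitem{DE} A. Douady and C. J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. \textbf{157} (1986), 23--48.

\bibitem{EMM} D. B. A. Epstein, A. Marden, and V. Markovic, \emph{Quasiconformal homeomorphisms and the convex hull boundary}, Ann. of Math. (2) \textbf{159} (2004), 305--336.

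\bibitem{He} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Universitext, Springer, New York, 2001.

\bibitem{LP} L. Liu and A. Papadopoulos, \emph{Some metrics on Teichm\"uller spaces of surfaces of infinite type}, Trans. Amer. Math. Soc. \textbf{363} (2011), 4109--4134.

\bibitem{Ma} K. Matsuzaki, \emph{Bi-Lipschitz quasiconformal extensions}, arXiv:2302.08951.

\bibitem{Mc} C. T. McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Annals of Mathematics Studies, vol. 142, Princeton Univ. Press, Princeton, NJ, 1996.

\bibitem{Re} H. M. Reimann, \emph{Invariant extension of quasiconformal deformations}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10} (1985), 477--492.

\bibitem{Th} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1978--1981.

\bibitem{Th2} W. P. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

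\bibitem{TV} P. Tukia and J. V\"ais\"al\"a, \emph{Quasiconformal extension from dimension $n$ to $n+1$}, Ann. of Math. (2) \textbf{115} (1982), 331--348.

\bibitem{Va} J. V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Mathematics, vol. 229, Springer, Berlin, 1971.

\bibitem{Wo} S. Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. (2) \textbf{109} (1979), 323--351.

\end{thebibliography}

\end{document}
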